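\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\sD}{\mathsf D}
\newcommand{\sj}{\mathsf j}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pfstep}[1]{$\bullet$\ \underline{\textit{#1}}}

\title[Ricci-flat metrics on $\R^n$]{Ricci-flat metrics on $\R^n$ with Euclidean volume growth and generic holonomy}
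\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq12$, we construct a complete Ricci-flat metric on $\R^n$ with Euclidean volume growth and holonomy group $SO(n)$. The metric is asymptotically dilation-invariant away from an axis, with tangent cone $\R\times C(\Sph^p\times\Sph^q)$ at infinity. Along the two ends of the axis it is asymptotically translation-invariant, and modeled on the products of $\R$ with the two B\"ohm metrics. It is thus a Ricci-flat analogue of the Bombieri--De Giorgi--Giusti minimal graph.

We reduce the Einstein equations to a single quasilinear elliptic equation, of which all of these models together form one degenerate homogeneous solution. Inverting the linearization at this solution, with weights between its two indicial roots, produces the barriers which control the construction.
\end{abstract}

\maketitle

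\section{Introduction}

Consider, for integers $p,q\geq2$ with sum $N=p+q$, the Ricci-flat cone
\[
 \cC=\Bigl((0,\infty)_s\times\Sph^p\times\Sph^q,\ ds^2+\tfrac{p-1}{N-1}s^2g_{\Sph^p}+\tfrac{q-1}{N-1}s^2g_{\Sph^q}\Bigr),
\]
with its vertex added. Two features of the product $\R_t\times\cC$, which has dimension $n=N+2$, matter here.
\begin{enumerate}
\item It is homogeneous under dilations in $(t,s)$, and singular along the $t$-axis.
\item One can remove the singularity by giving up this homogeneity while keeping the invariance under $t$-translations. Indeed, B\"ohm \cite{Bo98,Bo99} constructed complete Ricci-flat manifolds $\cB_+\cong\R^{p+1}\times\Sph^q$ and $\cB_-\cong\Sph^p\times\R^{q+1}$ asymptotic to $\cC$.
\end{enumerate}
A space which resembles $\R\times\cB_+$ at one end of the axis and $\R\times\cB_-$ at the other can have trivial topology: think of $\R^{p+1}_x\times\R^{q+1}_y$ with $t=|y|^2-|x|^2$. We show that this picture is realized by a Ricci-flat metric.

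This answers, in all dimensions $n\geq12$, the following question: \emph{does $\R^n$ carry a complete Ricci-flat metric of Euclidean volume growth whose holonomy is generic?} For $n\leq4$, every complete Ricci-flat metric of Euclidean volume growth on $\R^n$ is flat. The first non-flat examples were the Calabi--Yau metrics of Li \cite{Li}, Conlon--Rochon \cite{CR}, and Sz\'ekelyhidi \cite{Sz}. To our knowledge, all previous examples have had special holonomy, and in odd dimensions only Riemannian products were known.

For $N\geq10$, let $\gamma\in(2,3]$ be the smaller root of
\begin{equation}\label{EqGamma}
 \gamma^2-(N-1)\gamma+2(N-1)=0.
\end{equation}
We scale $\cB_\pm$ so that their singular orbits have radius $1$.

\begin{theorem}[Ricci-flat metrics on $\R^n$]\label{Thm}
Suppose that $p,q\geq2$ satisfy
\begin{equation}\label{EqPQ}
 4(p-q)^2<3pq(p+q-9).
\end{equation}
Then there is a smooth complete Ricci-flat metric $g$ on $\R^n=\R^{p+1}_x\times\R^{q+1}_y$, invariant under $O(p+1)\times O(q+1)$, with the following properties.
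\begin{enumerate}
\item\label{ItHol} The holonomy group of $g$ is $SO(n)$.
\item\label{ItD} {\rm(Dilation model.)} The metric $g$ has Euclidean volume growth, and $(\R^n,R^{-2}g,0)\to\R\times\cC$ in the pointed Gromov--Hausdorff sense as $R\to\infty$.
\item\label{ItT} {\rm(Translation models.)} In the same sense, $(\R^n,|y|^{-2}g,(0,y))\to\R\times\cB_+$ as $|y|\to\infty$, and $(\R^n,|x|^{-2}g,(x,0))\to\R\times\cB_-$ as $|x|\to\infty$.
\item\label{ItRate} In each of the totally geodesic submanifolds $\{x=0\}$ and $\{y=0\}$, the orbit at intrinsic distance $t\geq1$ from $0$ is a round sphere of radius comparable to $t^{1/\gamma}$.
\end{enumerate}
\end{theorem}

Condition \eqref{EqPQ} holds if $N\geq10$ and $|p-q|\leq1$, and for all $p,q\geq2$ if $N\geq16$. Different pairs $\{p,q\}$ give different tangent cones. Therefore:

\begin{corollary}[All large dimensions]
For every $n\geq12$, the space $\R^n$ carries a complete Ricci-flat metric with Euclidean volume growth and holonomy $SO(n)$. For $n\geq18$, there are at least $\lfloor n/2\rfloor-2$ such metrics, no two of which are homothetic.
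\end{corollary}

\subsection{Overview of the construction}

The organizing idea is taken from Hintz's analysis of 3b-operators \cite{Hi}. An object which is approximately translation-invariant near an axis and approximately dilation-invariant elsewhere is controlled by two models, which agree at the corner between the two regimes. To pass information from one regime to the other, one inverts the zero frequency part of the translation model with a weight lying between its indicial roots at that corner. We use this principle in a nonlinear setting, with barriers in place of the pseudodifferential calculus of \cite{Hi}.

\textbf{A scalar equation.} We use the radii $a,b$ of the two spheres as coordinates. The whole metric is then determined by one function $k(a,b)$ and its first derivatives, and the Einstein equations become a single equation $P(k)=\Delta k+(\text{quadratic terms})=0$. It is elliptic precisely where the metric is positive definite.

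\textbf{The models.} The coordinates $a,b$ do not see the variable $t$. Thus $\R\times\cC$ and the rescalings of $\R\times\cB_\pm$ correspond to curves in the $(a,b)$-quadrant. These curves foliate the quadrant, and together they define a homogeneous solution $k_0$ at which ellipticity degenerates everywhere.

\textbf{The normal operator.} The linearization of $P$ at $k_0$ only differentiates along these curves. It is the zero frequency operator of the translation model. In terms of the decay rate of $1-k/k_0$, its indicial roots are
\[
 \beta_0:=2\gamma-2\qquad\text{and}\qquad N-1.
\]

\textbf{Approximating solutions.} We solve a Dirichlet problem with boundary values $\tau k_0$ for every $\tau\in(0,1)$, and rescale as $\tau\to1$. The difficulty is to find a scale at which the limit is neither flat nor degenerate. Barriers with weights in $(\beta_0,N-1)$ show that $(1-\tau)^{1/\beta_0}$ is such a scale, unless there is a solution which approaches $k_0$ very rapidly. A flux identity excludes this possibility.

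\subsection{Related literature and future directions}

The metrics of \cite{Li,CR,Sz} also have tangent cones which are singular along an axis. They are obtained by correcting an approximate solution at infinity using the complex Monge--Amp\`ere equation, a tool which is not available here. Complete Ricci-flat metrics of generic holonomy on $\R^n$ with \emph{smaller} volume growth are known in even dimensions; see \cite{BB,Chi}. These have cohomogeneity one, as do B\"ohm's metrics, whereas ours have cohomogeneity two.

The geometry of Theorem~\ref{Thm} parallels that of the minimal graphs of Bombieri--De Giorgi--Giusti \cite{BDG} and Simon \cite{Si}, with the B\"ohm metrics playing the role of the Hardt--Simon foliation \cite{HS}. Several techniques are borrowed as well. The use of the orbit radius as a coordinate is familiar from rotationally symmetric Ricci flow; see for instance \cite{ACK}. Our continuity argument follows the minimal branch of solutions, as for supercritical semilinear equations \cite{JL}. The proof of Proposition~\ref{PropJ} is modeled on Bartnik's gradient estimate for maximal spacelike hypersurfaces \cite{Ba}.

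\begin{remark}[Further directions]
We do not treat the dimensions $5\leq n\leq11$. For $N\leq8$ the roots of \eqref{EqGamma} are not real, and the foliation on which we rely does not exist. We also leave open whether $g$ is unique up to scaling; for the Bombieri--De Giorgi--Giusti graph, see \cite{Wa}.
\end{remark}

\subsection{Guide to the paper}

We derive the scalar equation in \S\ref{SR}. The models and barriers are the subject of \S\ref{SM}. We solve the Dirichlet problem in \S\ref{SD}, obtain uniform bounds as $\tau\to1$ in \S\ref{SU}, and prove Theorem~\ref{Thm} in \S\ref{SP}. We assume \eqref{EqPQ} throughout. Constants $c,C>0$ depend only on $p,q$ unless indicated otherwise, and $f\simeq f'$ means $cf\leq f'\leq Cf$.

\section{Reduction to a scalar equation}\label{SR}

\subsection{The equation}

Write $a=|x|$, $b=|y|$, $r=(a^2+b^2)^{1/2}$, and let $\Pi=\{a>0,\ b>0\}$. Put $D_a=a\pa_a$, $D_b=b\pa_b$, $\nu=(pq/N)^{1/2}$, and
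\[
 \rho=p\log a+q\log b,\qquad \sigma=\nu\log\frac ab,\qquad V=\frac{p(p-1)}{a^2}+\frac{q(q-1)}{b^2}.
\]
In the coordinates $(\rho,\sigma)$ on $\Pi$ we have $\pa_\rho=(D_a+D_b)/N$, $\pa_\sigma=\nu(D_a/p-D_b/q)$, and $V_\rho=-2V/N$.

We regard a function $k(a,b)$ as an $O(p+3)\times O(q+3)$-invariant function on
\[
 \E:=\R^{p+3}_x\times\R^{q+3}_y.
\]
Regularity of $k$ always refers to $\E$. We write $\pa k$ and $\Delta k$ for its Euclidean gradient and Laplacian there, so that $\Delta=a^{-2}(D_a^2+(p+1)D_a)+b^{-2}(D_b^2+(q+1)D_b)$. Define
\begin{equation}\label{EqXYZ}
 X=\frac{(q+1)k+D_bk}{p},\qquad Y=\frac{(p+1)k+D_ak}{q},\qquad Z=-k-\frac{D_ak}{2p}-\frac{D_bk}{2q},
\end{equation}
and let $H=H(k)$ be the quadratic form on covectors whose matrix in the coordinates $(a,b)$ is
\[
 H=\begin{pmatrix}1-a^2X&-abZ\\-abZ&1-b^2Y\end{pmatrix}.
\]
Direct substitution gives
\begin{equation}\label{EqH}
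\begin{gathered}
 m:=H(d\rho,d\rho)=\frac{p^2}{a^2}+\frac{q^2}{b^2}-Nk,\qquad H(d\rho,d\sigma)=-\tfrac12m_\sigma,\\
 T:=H(d\sigma,d\sigma)=m_\rho+\tfrac{N+1}{N}m-V.
\end{gathered}
\end{equation}
We set $\sD=mT-\frac14m_\sigma^2=Npq(ab)^{-2}\det H$.

Where $H>0$, we let $h=H^{-1}$. We then write $\nabla$, $\la\cdot,\cdot\ra$, $\Delta_h$, and $K$ for the connection, inner product, Laplacian, and Gauss curvature of $h$, and we put
\[
 w=\sqrt m=|\nabla\rho|,\qquad J=\sqrt{\det H},\qquad \sj=\sqrt{\sD},\qquad L=\Delta_h+\la\nabla\rho,\nabla\,\cdot\,\ra.
\]
The equation we shall solve is
\begin{equation}\label{EqP}
 P(k):=\cM k+N(k+k_\rho)^2+(N+2)\bigl(k^2+\tfrac12k_\sigma^2\bigr)=0,
\end{equation}
where $\cM:=\Delta-XD_a^2-2ZD_aD_b-YD_b^2$. This is a quasilinear equation on $\E$ with polynomial coefficients. Its principal part is given by the matrix
\begin{equation}\label{EqA}
 \mathsf a=I-X\,x\otimes x-Z(x\otimes y+y\otimes x)-Y\,y\otimes y,
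\end{equation}
whose eigenvalues are $1$ and those of $H$. Moreover $P(k)=\Delta k+B(k)$, where $B$ is homogeneous quadratic in $k$. The equation and the condition $H>0$ are preserved by the dilations $k\mapsto k^{(\mu)}:=\mu^{-2}k(\cdot/\mu)$.

\begin{lemma}[Meaning of $P$]\label{LemmaId}
Let $F=m+m_\rho-\frac12m_{\sigma\sigma}-V$. For all $k\in C^2$, we have on $\Pi$
\begin{equation}\label{EqId}
 \sD F-\tfrac12H(d\rho,d\sD)=\tfrac N2\,m\,P(k).
\end{equation}
If $H>0$, the left hand side equals $\sD\,(L\rho-V)$.
\end{lemma}

\begin{proof}
The last statement follows from \eqref{EqH} and the formula $Lu=\sj e^{-\rho}\pa_i(e^\rho\sj^{-1}H^{il}\pa_lu)$ in the coordinates $(\rho,\sigma)$. Upon expanding $d\sD$, the left hand side of \eqref{EqId} becomes $-\frac12m\mathcal R$, where
\begin{align*}
 \mathcal R={}&mm_{\rho\rho}-m_\sigma m_{\rho\sigma}+Tm_{\sigma\sigma}-(m+m_\rho)^2-\tfrac{N+2}{N}\bigl(m^2+\tfrac12m_\sigma^2\bigr)\\
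 &+V\bigl(3m_\rho+\tfrac{4(N+1)}{N}m-2V\bigr)+\tfrac12V_\sigma m_\sigma.
\end{align*}
Insert $m=p^2a^{-2}+q^2b^{-2}+u$ with $u=-Nk$. The terms independent of $u$ cancel, since $k=0$ gives $H=I$ and thus $L\rho=V$. The terms quadratic in $u$ are obtained by setting $V=0$ and $m=u$, and they sum to $-NB(k)$.

Among the linear terms, consider those with a factor $a^{-2}$. The second order ones give $a^{-2}D_a^2u$, and the coefficients of $a^{-2}u$, $a^{-2}u_\rho$, $a^{-2}u_\sigma$ are $0$, $p(p+1)$, $\nu(p+1)$, respectively. Since $D_a=p\pa_\rho+\nu\pa_\sigma$, their sum is $a^{-2}(D_a^2+(p+1)D_a)u$. The terms with a factor $b^{-2}$ are analogous. Hence $\mathcal R=-NP(k)$.
\end{proof}

\subsection{The associated metric}

Let $G=p(d\log a)^2+q(d\log b)^2=N^{-1}d\rho^2+d\sigma^2$.

\begin{proposition}[Solutions give Ricci-flat metrics]\label{PropRic}
Let $k$ be a smooth solution of \eqref{EqP} with $H>0$ on an invariant open set. On the corresponding subset of $\R^{p+1}\times\R^{q+1}$, the matrix \eqref{EqA} is the inverse of a smooth Ricci-flat metric $g$. Over $\Pi$, we have $g=h+a^2g_{\Sph^p}+b^2g_{\Sph^q}$ and
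\begin{equation}\label{EqEin}
 L\log a=\frac{p-1}{a^2},\quad L\log b=\frac{q-1}{b^2},\quad \nabla^2\rho=Kh-G,\quad 2K=V-m+\tr G.
\end{equation}
\end{proposition}

\begin{proof}
The functions $X,Y,Z$ restrict to smooth functions on $\R^{p+1}\times\R^{q+1}$, so $g$ is smooth. The first three equations in \eqref{EqEin} are the equations $\operatorname{Ric}(g)=0$ for a doubly warped product.

Put $\mu=\frac12(V-m+\tr G)=\frac12m_\rho+m/N$. By \eqref{EqH},
\[
 (\nabla^2\rho+G)(\nabla\rho,\cdot)=\tfrac12dm+\tfrac mNd\rho-\tfrac12m_\sigma\,d\sigma=\mu\,d\rho.
\]
By Lemma~\ref{LemmaId}, we have $\Delta_h\rho=V-m$, so the trace of $\nabla^2\rho+G$ is $2\mu$. As the dimension is two, $\nabla^2\rho+G=\mu h$.

We take the divergence of this identity, using $\operatorname{div}\nabla^2\rho=d\Delta_h\rho+K\,d\rho$ and $\frac12dm=\mu\,d\rho-G(\nabla\rho,\cdot)$. With $E_a=L\log a-(p-1)a^{-2}$ and $E_b=L\log b-(q-1)b^{-2}$, the result is
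\[
 (K-\mu)\,d\rho+pE_a\,d\log a+qE_b\,d\log b=0.
\]
Thus $E_a=E_b=\mu-K$. Since $pE_a+qE_b=L\rho-V=0$, all three quantities vanish.
\end{proof}

Note that \eqref{EqEin} gives $L\sigma=-\frac12V_\sigma$ and $L=\cM-2a^{-2}D_a-2b^{-2}D_b$.

\begin{lemma}[Equation for the Jacobian]\label{LemmaJac}
Suppose in addition that $H\leq C$ and $w\simeq a^{-1}+b^{-1}$. Then on $\Pi$,
\[
 |K|\leq Cw^2,\qquad |L\sj|\leq C\bigl(w|\nabla\sj|+w^2\sj\bigr),\qquad L\log J\leq Cw^2-\tfrac12|\nabla\log J|^2.
\]
\end{lemma}

\begin{proof}
Choose an oriented orthonormal frame with $\nabla\rho=we_1$ and $\nabla\sigma=s_1e_1+s_2e_2$, $s_2>0$. Then $\sj=\nabla\rho\wedge\nabla\sigma=ws_2$. We have $s_1,s_2=O(w)$, and hence $K$ and $\Delta_h\sigma$ are $O(w^2)$.

By \eqref{EqEin}, the Bochner formula reads $L\nabla u=\nabla Lu+G(\nabla u)$. Denoting covariant derivatives by numerical indices, we obtain
\[
 L\sj=\bigl(V_\rho-\tfrac12V_{\sigma\sigma}+\tr G\bigr)\sj+2(\rho_{11}-\rho_{22})\sigma_{12}+2\rho_{12}(2\sigma_{22}-\Delta_h\sigma).
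\]
Here $\rho_{11}-\rho_{22}=O(w^2)$ and $\rho_{12}=-s_1s_2=O(\sj)$. Differentiating $\sj$ gives
\[
 w\sigma_{12}=\sj_1-(K-m/N)s_2,\qquad w\sigma_{22}=\sj_2+Ks_1.
\]
This proves the second estimate. The third follows since $J$ is a constant multiple of $ab\,\sj$.
\end{proof}

\section{The models and their normal operator}\label{SM}

\subsection{The B\"ohm metrics}

By \cite{Bo98,Bo99}, the manifold $\cB_+$ has a smooth complete Ricci-flat metric $ds^2+a(s)^2g_{\Sph^p}+b(s)^2g_{\Sph^q}$ with $a$ odd, $b$ even, and $\dot a(0)=b(0)=1$. It converges to $\cC$ as $s\to\infty$. With $w_0=\dot\rho$, the Einstein equations read
\begin{equation}\label{EqODE}
\begin{gathered}
 \ddot a=(p-1)\frac{1-\dot a^2}{a}-q\frac{\dot a\dot b}{b},\qquad \ddot b=(q-1)\frac{1-\dot b^2}{b}-p\frac{\dot a\dot b}{a},\qquad p\frac{\ddot a}a+q\frac{\ddot b}b=0.
\end{gathered}
\end{equation}
They imply $\frac{N-1}{N}w_0^2-\dot\sigma^2=V$ and $\dot w_0=-w_0^2/N-\dot\sigma^2$. Let $\sigma_0$ be the constant value of $\sigma$ on $\cC$. Monotonicity properties of the following kind go back to \cite{Bo98}; we give a proof of the version we need.

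\begin{lemma}[Monotonicity and asymptotics]\label{LemmaBohm}
On $\cB_+$, we have $\dot\sigma>0$ and $\ddot a<0<\ddot b$ for $s>0$. There is $\kappa>0$ so that each of the functions $s^\gamma(\sigma_0-\sigma)$, $a/s$, $b/s$ equals a positive constant plus $O(s^{-\kappa})$ as $s\to\infty$. These error bounds persist under repeated application of $s\frac{d}{ds}$.
\end{lemma}

\begin{proof}
Let $\xi=(\dot a/a-\dot b/b)/w_0$ and $\eta=((p-1)a^{-2}-(q-1)b^{-2})/w_0^2$. With ${}'=N\frac{d}{d\rho}$, we have
\begin{align*}
 \xi'&=N\eta-(N-1)\xi+pq\xi^3,\\
 N\eta'&=-2\xi\bigl(N-1-pq\xi^2+N(q-p)\eta-Npq\xi\eta\bigr).
\end{align*}
At $s=0$, we have $\xi=1/p$ and $N\eta/\xi=N(p-1)/p>4$. On the half-line $N\eta=4\xi>0$,
\[
 (N\eta-4\xi)'=\xi\bigl(2(N-9)-8(q-p)\xi+6pq\xi^2\bigr),
\]
which is positive by \eqref{EqPQ}. On the half-line $\xi=0<\eta$, we have $\xi'>0$. Thus $N\eta>4\xi>0$ for all $s$, and in particular $\dot\sigma>0$.

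The limit point $(\xi,\eta)=0$ is a node whose two decay rates are the roots $\gamma<4<N-1-\gamma$ of \eqref{EqGamma}. The fast eigendirection is $N\eta=\gamma\xi$, which lies outside our region. The trajectory therefore decays at the exact rate $e^{-\gamma\rho/N}$, with exponentially small relative errors. Integration gives the stated asymptotics, and the differential equations give those of the derivatives.

Finally, $\ddot b(0)=\frac{q-1}{p+1}>0$. At a first zero of $\ddot b$, we would have $\ddot a=0$ and $\dot a/a>\dot b/b>0$. Differentiating \eqref{EqODE} would then give $\frac{d}{ds}\ddot b=p\frac{\dot a\dot b}{a}(\frac{\dot a}{a}-\frac{\dot b}{b})>0$, which is impossible.
\end{proof}

The same holds on $\cB_-$ with $a$ and $b$ interchanged. Hence the dilates of the two curves $s\mapsto(a,b)$, together with the ray $\{\sigma=\sigma_0\}$, partition the closed quadrant. We call these curves \emph{leaves}. From now on, a dot denotes the $s$-derivative along the leaves, and $v=(\dot a,\dot b)$. Note that $|v|\simeq1$.

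\subsection{The homogeneous solution}

We now regard $w_0=\dot\rho$ as a function on $\Pi$. It is homogeneous of degree $-1$, and $w_0\simeq a^{-1}+b^{-1}$. Define $k_0$ by
\[
 m_0:=w_0^2=\frac{p^2}{a^2}+\frac{q^2}{b^2}-Nk_0.
\]

\begin{proposition}[Properties of $k_0$]\label{PropK0}
The function $k_0$ is positive and homogeneous of degree $-2$. It is of class $C^{2,\alpha}$ on $\E\setminus\{0\}$ for some $\alpha>0$, and smooth away from $\{\sigma=\sigma_0\}$. We have $H(k_0)=v\otimes v$ and $P(k_0)=0$. For $0<\tau<1$, we have $P(\tau k_0)\leq0$, and $P(\tau k_0)$ does not vanish identically.
\end{proposition}

\begin{proof}
Near $a=0$, the function
\[
 Nk_0=p^2\frac{1-\dot a^2}{a^2}+q^2\frac{1-\dot b^2}{b^2}-2pq\frac{\dot a\dot b}{ab}
\]
is smooth and even in $s$. Thus $k_0$ is smooth there, and likewise near $b=0$.

By homogeneity, $\pa_\rho m_0=-2m_0/N$. Comparing this with the formula for $\dot w_0$ gives $\pa_\sigma m_0=-2w_0\dot\sigma$. By Lemma~\ref{LemmaBohm}, the quotient $f=\dot\sigma/w_0$ is a $C^{1,\alpha}$ function of $\sigma$ with $f(\sigma_0)=0$ and $f'(\sigma_0)=-\gamma/N$. Since
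\begin{equation}\label{EqM0}
 V=\bigl(\tfrac{N-1}N-f^2\bigr)m_0,\qquad \pa_\sigma m_0=-2fm_0,
\end{equation}
we conclude that $m_0\in C^{2,\alpha}$. The three quantities in \eqref{EqH} equal $\dot\rho^2$, $\dot\rho\dot\sigma$, $\dot\sigma^2$, so $H(k_0)=v\otimes v$. Hence $\sD=0$, and \eqref{EqId} gives $P(k_0)=0$.

By Lemma~\ref{LemmaBohm}, $\dot a^2$ is decreasing and $\dot b^2$ is increasing as a function of $\sigma$, and both are less than $1$ on $\Pi$. By \eqref{EqXYZ}, this gives $\pa_a(a^{p+1}k_0)=qa^p(1-\dot b^2)/b^2>0$ and its analogue in $b$, so $k_0>0$. It also gives
\[
 a^2b^2\Delta k_0=-qD_a(\dot b^2)-pD_b(\dot a^2)<0\qquad\text{on }\Pi\setminus\{\sigma=\sigma_0\}.
\]
Finally, $P(\tau k_0)=\tau\Delta k_0+\tau^2B(k_0)=\tau(1-\tau)\Delta k_0$.
\end{proof}

For any function $k$, we put
\[
 \theta=\frac{k}{k_0},\qquad \delta=1-\theta,\qquad \varpi=\frac{a^2b^2k_0}{pq}\simeq w_0^{-2}.
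\]
Write $u^\perp=(\pa_bu,-\pa_au)$, and let $\odot$ denote the symmetrized tensor product. Since $H(k)$ is affine in $k$, we find
\begin{equation}\label{EqHat}
 H(k)=\hat H+\varpi\,\rho^\perp\odot\delta^\perp,\qquad \hat H:=\delta I+\theta\,v\otimes v.
\end{equation}
We record three consequences. Taking determinants gives
\begin{equation}\label{EqDet}
 \det H=\det\hat H+\varpi H(d\rho,d\delta)+\tfrac{Npq}4\Bigl(\frac{\varpi}{ab}\Bigr)^2\delta_\sigma^2.
\end{equation}
Evaluating \eqref{EqHat} on the covector $(\dot b,-\dot a)$ shows that if $H>0$, then
\begin{equation}\label{EqLeaf}
 \varpi w_0\,\dot\delta+|v|^2\delta>0.
\end{equation}
Lastly, on $\{ab=0\}$ we have $H=\hat H$, with eigenvalues $1$ and $\delta$.

\subsection{The normal operator and barriers}

Let $\cN$ be the linearization of $P$ at $k_0$, so that
\begin{equation}\label{EqExp}
 P(k_0-\psi)=-\cN\psi+B(\psi).
\end{equation}

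\begin{lemma}[Normal operator]\label{LemmaN}
Away from $\{\sigma=\sigma_0\}$, we have
\[
 \cN\psi=\frac{\dot\sigma^2}{w_0}\frac{d}{ds}\biggl[\frac{m_0e^{-\rho}}{\dot\sigma^2}\frac{d}{ds}\Bigl(\frac{e^\rho\psi}{w_0}\Bigr)\biggr].
\]
On $\{\sigma=\sigma_0\}$, we have $\cN e^{-(2+\beta)\rho/N}=(N-1-\beta)(\beta_0-\beta)s^{-2}e^{-(2+\beta)\rho/N}$.
\end{lemma}

\begin{proof}
For $k=k_0-\eps\psi$, we have $m=m_0+N\eps\psi$ and $\sD=\eps\sD_1+O(\eps^2)$, where
\[
 \sD_1=N\bigl(w_0\dot\psi+(m_0-\dot w_0)\psi\bigr)=Nm_0e^{-\rho}\frac{d}{ds}\Bigl(\frac{e^\rho\psi}{w_0}\Bigr).
\]
Differentiating $\pa_\sigma m_0=-2w_0\dot\sigma$ along a leaf shows that $F=w_0\ddot\sigma/\dot\sigma$ for $k=k_0$. The terms of order $\eps$ in \eqref{EqId} now give $Nw_0\cN\psi=\dot\sD_1-2(\ddot\sigma/\dot\sigma)\sD_1$, which is the first formula. The second follows by continuity from Lemma~\ref{LemmaBohm}.
\end{proof}

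Write $[\psi]_l=\sum_{i\leq l}r^i|\pa^i\psi|$, so that $|B(\psi)|\leq C[\psi]_1[\psi]_2$.

\begin{proposition}[Inversion in the indicial gap]\label{PropBar}
\begin{enumerate}
\item For each $\beta\in(\beta_0,N-1)$, there is a positive function $\psi_\beta\in C^2(\E\setminus\{0\})$, homogeneous of degree $-2-\beta$, with $\cN\psi_\beta\leq-c_\beta r^{-4-\beta}$.
\item There are $\beta_1\in(\beta_0,\beta_0+1)$ and a $C^2$ function $\psi_0$ on $\{r\geq1\}$ with
\[
 \psi_0\simeq r^{-2-\beta_0},\qquad |\cN\psi_0|\leq Cr^{-4-\beta_1},\qquad [\psi_0]_l\leq Cr^{l/3}\psi_0\quad(l=1,2).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\beta\in[\beta_0,N-1)$. On the leaf of $\cB_+$, put $\phi=b^{\beta_0-\beta}$ and
\[
 \psi=w_0e^{-\rho}\int_0^s\frac{e^\rho\dot\sigma^2}{m_0}\,\phi\,ds.
\]
This function is smooth, positive, and even in $s$. By Lemma~\ref{LemmaN}, $\cN\psi=\dot\sigma^2\dot\phi/w_0$. This vanishes if $\beta=\beta_0$, and is otherwise comparable to $-(1+s)^{-4-\beta}$.

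Because $\beta<N-1$, the integral diverges like $s^{N-1-\beta}$. After multiplying $\psi$ by a positive constant, Lemma~\ref{LemmaBohm} thus gives
\begin{equation}\label{EqPsi}
 \psi=\bigl(1+O(|\sigma-\sigma_0|^{\kappa})\bigr)\psi_c,\qquad \psi_c:=e^{-(2+\beta)\rho/N},
\end{equation}
for some new $\kappa\in(0,1)$, with the same error bound after application of $s\frac d{ds}$. Extend $\psi$ to $\{\sigma<\sigma_0\}$ by homogeneity of degree $-2-\beta$, and repeat the construction with $\cB_-$ on $\{\sigma>\sigma_0\}$.

It remains to smooth $\psi$ across the ray. Let $\chi$ be a smooth function which vanishes on $[-\frac12,\frac12]$ and equals $1$ outside $[-1,1]$. Replace $\psi$ by
\[
 \psi_c+\chi\Bigl(\frac{\sigma-\sigma_0}{\mu}\Bigr)(\psi-\psi_c),
\]
where $\mu$ is a small constant if $\beta>\beta_0$, and $\mu=r^{-1/3}$ if $\beta=\beta_0$. The derivatives of the cutoff along $r\frac{d}{ds}$ are bounded uniformly in $\mu$, since $\dot\sigma=O(|\sigma-\sigma_0|/r)$. By Lemma~\ref{LemmaN} and \eqref{EqPsi}, the image of the new function under $\cN$ equals
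\[
 \bigl((N-1-\beta)(\beta_0-\beta)+O(\mu^\kappa)\bigr)s_c^{-2}\psi_c
\]
on $\{|\sigma-\sigma_0|\leq\mu\}$. Here $s_c\simeq r$ is the value of $s$ on $\cC$ corresponding to $\rho$. Each transversal derivative costs at most a factor $\mu^{-1}$. Both claims follow, with $\beta_1=\beta_0+\kappa/3$.
\end{proof}

We shall use barriers in the following way. Suppose $k$ solves \eqref{EqP} with $H(k)>0$, and $\bar k\in C^2$ touches $k$ from above at an interior point. At that point $P(\bar k)=\mathsf a^{il}\pa_i\pa_l(\bar k-k)\geq0$. Thus a function with $P(\bar k)<0$ cannot touch $k$ from above, and likewise a function with $P(\bar k)>0$ cannot touch $k$ from below.

\section{The Dirichlet problem}\label{SD}

Let $\Omega=\{k_0>1\}\cup\{0\}\subset\E$. This is a bounded star-shaped domain of class $C^{2,\alpha}$.

\begin{definition}[Admissible solutions]
An invariant function $k\in C^{2,\alpha}(\overline\Omega)$ is \emph{admissible} for $\tau\in(0,1)$ if $P(k)=0$ in $\Omega$ and $k=\tau$ on $\pa\Omega$, and if on $\overline\Omega$ we have
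\[
 H(k)>0,\qquad S:=2k+r\pa_rk>0.
\]
\end{definition}

Admissible solutions are smooth in $\Omega$. The function $S$ is the derivative of $k$ along the dilations, so it solves the linearized equation. Moreover $S=k_0\,r\pa_r\theta$, so $\theta$ increases along rays.

\subsection{A priori estimates}

\begin{lemma}[Basic bounds]\label{LemmaBasic}
Admissible solutions satisfy the following bounds, uniformly in $\tau$. We have $\tau\leq k\leq\tau k_0$, $H\leq C$, and $w\simeq a^{-1}+b^{-1}$. On $\pa\Omega$, we have $|\pa k|\leq C$. On $\Pi\cap\Omega$,
\[
 abr\,|\pa k|\leq C,\qquad |\nabla\theta|\leq Cw,\qquad |L\theta|\leq Cw^2.
\]
\end{lemma}

\begin{proof}
Since $\cM k\leq0$, we have $k\geq\tau$. The monotonicity of $\theta$ gives $k\leq\tau k_0$. These bounds imply $|\pa k|\leq|\pa k_0|$ on $\pa\Omega$, and $m_0\leq m\leq p^2a^{-2}+q^2b^{-2}$.

Let $A=1-a^2X=|\nabla a|^2$, which equals $1$ at $a=0$ and is bounded on $\pa\Omega$. Where $a>0$, we have $\Delta_ga=(p-1+A)/a$ and $|\nabla_g^2a|^2\geq pA^2/a^2$. Bochner's formula for the Ricci-flat metric $g$ gives
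\[
 \tfrac12\Delta_gA\geq a^{-1}\la\nabla a,\nabla A\ra+(p-1)a^{-2}A(A-1).
\]
Thus $A$ has no interior maximum exceeding $1$. The same applies to $|\nabla b|^2$, and so $H\leq C$.

Suppose now that $a\leq b$; the other case is symmetric. From $0<H\leq C$ and \eqref{EqXYZ}, we get
\[
 |k|+|Y|+|D_ak|\leq Cb^{-2},\qquad |Z|+|D_bk|+|X|\leq C(ab)^{-1}.
\]
Hence $|\pa k|\leq C/(ab^2)$ and $|\nabla k|\leq Cwk_0$. Using \eqref{EqP} and $L=\cM-2a^{-2}D_a-2b^{-2}D_b$, we also get $|Lk|\leq Cw^2k_0$. Since $|\nabla k_0|\leq Cwk_0$ and $|Lk_0|\leq Cw^2k_0$, the bounds on $\theta$ follow.
\end{proof}

The main estimate states that ellipticity can only degenerate where $k$ approaches $k_0$.

\begin{proposition}[Nondegeneracy]\label{PropJ}
For every $\theta_1<1$, there is $c>0$ so that all admissible solutions, for all $\tau$, satisfy $J\geq c$ on $\{\theta\leq\theta_1\}$.
\end{proposition}

\begin{proof}
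Let $\theta_2=(1+\theta_1)/2$. In this proof, constants may depend on $\theta_1$, but not on the large parameter $\Lambda$. The function
\[
 \Phi=\log J-\Lambda\log(\theta_2-\theta)
\]
attains its minimum over $\{\theta<\theta_2\}\subset\overline\Omega$ at some point $z$. It suffices to show that $J(z)\geq J_0$ for some constant $J_0>0$, when $\Lambda$ is large.

Suppose that $J(z)<J_0$, with $J_0$ small. On $\{ab=0\}$ we have $J^2=\delta\geq1-\theta_2$, so $z\in\Pi$. Since $\det\hat H\geq(1-\theta_2)^2$, the identity \eqref{EqDet} gives
\begin{equation}\label{EqTrans}
 \la\nabla\rho,\nabla\theta\ra\geq cw^2\qquad\text{at }z.
\end{equation}

\pfstep{Interior minimum.} At $z$, we have $\nabla\log J=-\Lambda\nabla\theta/(\theta_2-\theta)$. By \eqref{EqTrans}, the quantity $u=|\nabla\theta|/(\theta_2-\theta)$ is at least $cw/(\theta_2-\theta)$. Lemmas~\ref{LemmaJac} and \ref{LemmaBasic} give
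\[
 0\leq L\Phi\leq Cw^2-\tfrac12\Lambda^2u^2+\Lambda u^2+\frac{C\Lambda w^2}{\theta_2-\theta}\leq\bigl(C+C\Lambda-\tfrac12\Lambda^2\bigr)u^2.
\]
This is false for large $\Lambda$.

\pfstep{Boundary minimum.} On $\pa\Omega$, we have $|\pa\theta|\leq C$, so \eqref{EqHat} gives $|H-\hat H|\leq Cab$. Since $J(z)$ is small, $z$ therefore lies in a fixed compact subset of $\Pi$.

The covector $d\theta$ is an outward conormal. At a minimum, $d\log J$ is thus equal to $-\Lambda'd\theta$ with $\Lambda'\geq\Lambda$. By \eqref{EqTrans}, the function $D=\det H$ satisfies
\begin{equation}\label{EqBdry}
 |\la\nabla\rho,\nabla D\ra|\geq c\Lambda D,\qquad |\pa D|\leq C|\la\nabla\rho,\nabla D\ra|\qquad\text{at }z.
\end{equation}
On the other hand, differentiating $D$ in the coordinates $(a,b)$ gives
\[
 \pa_lD=-\frac{a^2b^2}{pq}(\nabla\rho)^i\pa_i\pa_lk+O(1).
\]
The vector $\nabla\rho$ is bounded, and uniformly transversal to $\pa\Omega$ by \eqref{EqTrans}. The second tangential derivative of $k$ is bounded, because $k$ is constant on $\pa\Omega$. Hence $|\pa^2k|\leq C(1+|\pa D|)$ at $z$. Now \eqref{EqId} yields
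\[
 |\la\nabla\rho,\nabla D\ra|\leq CD(1+|\pa^2k|)\leq CD\bigl(1+|\la\nabla\rho,\nabla D\ra|\bigr).
\]
For small $J_0$, this gives $|\la\nabla\rho,\nabla D\ra|\leq CD$, contradicting \eqref{EqBdry} when $\Lambda$ is large.
\end{proof}

\begin{lemma}[Regularity]\label{LemmaReg}
Let $k$ be an invariant solution of \eqref{EqP} on a bounded invariant open set $U$, with $|k|\leq M$ and $M^{-1}\leq H\leq M$. Then all derivatives of $k$ are bounded on compact subsets of $U$, by constants depending only on $M$, $U$, the subset, and the order. If $U=\Omega$ and $k$ is admissible, then $\|k\|_{C^{2,\alpha}(\overline\Omega)}\leq C(M)$.
\end{lemma}

\begin{proof}
The equation has the form $\mathsf a^{il}\pa_i\pa_lk=O(1+|\pa k|^2)$ and is uniformly elliptic. The Krylov--Safonov theory therefore gives a uniform H\"older bound for $k$, up to the boundary in the second case \cite{Tr}, \cite[Chapter~9]{GT}. As in Lemma~\ref{LemmaBasic}, we have $abr|\pa k|\leq C$.

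Suppose that there were no uniform gradient bound. By a standard choice of points, we would find solutions $k$ and points $z$ with $\Gamma:=|\pa k(z)|$ arbitrarily large and $|\pa k|\leq2\Gamma$ on $B_{1/\Gamma}(z)$. On this ball $abr\leq C/\Gamma$. The derivative of \eqref{EqA} with respect to the argument $\pa k$ is $O(abr)$.

Hence $\tilde k(z')=k(z+z'/\Gamma)$ solves a uniformly elliptic equation whose principal coefficients are uniformly $C^1$ in $(z',\tilde k,\pa\tilde k)$, and whose lower order term is bounded. The H\"older estimates for the gradient \cite[Theorems~13.6 and 13.7]{GT}, which use ellipticity only along the solution, bound $\tilde k$ in $C^{1,\alpha'}$. But the oscillation of $\tilde k$ tends to $0$ as $\Gamma\to\infty$, by the H\"older bound for $k$. This contradicts $|\pa\tilde k(0)|=1$.

With $\pa k$ bounded, the same theorems and Schauder estimates finish the proof.
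\end{proof}

\begin{lemma}[Bound at the origin]\label{LemmaSup}
Let $k$ be an invariant solution of \eqref{EqP} on $B_1$ with $M^{-1}\leq H\leq M$, $S\geq0$, and $0\leq\theta\leq\theta_1<1$. Then $k\leq C(M,\theta_1)$.
\end{lemma}

\begin{proof}
Otherwise, take a sequence of solutions with $\max k\to\infty$, and dilate them so that $\max k=1$. Since $k\leq k_0$, the maximum is attained in a fixed ball. By Lemma~\ref{LemmaReg}, a subsequence converges to a nonzero solution on $\E$ with the same bounds.

As $S\geq0$, the dilates $k^{(\mu)}$ of this limit increase as $\mu\to0$. By Lemma~\ref{LemmaReg} again, they converge to a nonzero homogeneous solution $k_\infty\leq\theta_1k_0$ on $\E\setminus\{0\}$ with $H>0$. Let $\tau=\max k_\infty/k_0\in(0,1)$. Since $P(\tau k_0)\leq0$, the strong maximum principle gives $k_\infty=\tau k_0$. This is not a solution, by Proposition~\ref{PropK0}.
\end{proof}

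\subsection{Existence}

\begin{proposition}[Solvability]\label{PropEx}
For every $\tau\in(0,1)$, there is an admissible solution.
\end{proposition}

\begin{proof}
The linearization of $P$ at $0$ is $\Delta$. For small $\tau$, the implicit function theorem thus gives a solution $k=\tau+O(\tau^2)$, which is admissible.

The set of $\tau$ in question is open. Indeed, at an admissible solution, the linearized equation has the solution $S$, which is positive on $\overline\Omega$. The maximum principle, applied to quotients by $S$, shows that the linearized Dirichlet problem is injective. It is therefore invertible, and the implicit function theorem applies.

To prove that the set is closed, let $k_i$ be admissible for $\tau_i\to\tau\in(0,1)$. By Proposition~\ref{PropJ} and Lemmas~\ref{LemmaBasic}, \ref{LemmaSup}, and \ref{LemmaReg}, a subsequence converges in $C^2(\overline\Omega)$ to a solution $k\in C^{2,\alpha}(\overline\Omega)$ with $H>0$, $S\geq0$, and $k\leq\tau k_0$. The difference $\tau k_0-k$ is a nonnegative supersolution of a linear elliptic equation on $\Omega\setminus\{0\}$, and it is not identically zero. Hopf's lemma gives $S=-r\pa_r(\tau k_0-k)>0$ on $\pa\Omega$. The strong maximum principle for the linearized equation then gives $S>0$ in $\Omega$.
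\end{proof}

\section{Uniform estimates as $\tau\to1$}\label{SU}

\subsection{Two auxiliary estimates}

\begin{lemma}[Estimates away from the axes]\label{LemmaOut}
Let $k$ be admissible, and let $M>1$. At points with $M^{-1}\leq a/b\leq M$ and $r\leq c(M)$, we have
\[
 |\delta_\sigma|\leq C(M)\,\delta^{1/2},\qquad J^2\leq C(M)\sup_{r/2\leq r'\leq2r}\delta,
\]
where the supremum is taken over the indicated annulus.
\end{lemma}

\begin{proof}
Since $H\leq C$, the $h$-ball of radius $cr$ around such a point lies in a region where $a\simeq b\simeq r$. On it, $|K|\leq Cr^{-2}$. Pull back $h$ by the exponential map, and use harmonic coordinates on a smaller ball; in these, the rescaled metric is uniformly $C^{1,\alpha}$ \cite{JK}. By Lemma~\ref{LemmaJac}, the positive function $\sj$ solves a linear elliptic equation with bounded coefficients there. The Harnack inequality and interior gradient estimates give
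\begin{equation}\label{EqHarnack}
 |\nabla\log\sj|\leq C/r.
\end{equation}
By \eqref{EqId}, $F=\la\nabla\rho,\nabla\log\sj\ra=O(r^{-2})$. Together with Lemma~\ref{LemmaBasic}, this gives $m_{\sigma\sigma}=O(r^{-2})$, and hence $|\delta_{\sigma\sigma}|\leq C$. We may apply this with $2M$ in place of $M$. Since $0\leq\delta\leq1$, the first estimate follows.

Now \eqref{EqDet} and $\det\hat H\leq C\delta$ give $J^2\leq C\delta+\varpi\la\nabla\rho,\nabla\delta\ra$. Integrate this along a segment of length $cr$ of an integral curve of $\nabla\rho$. By \eqref{EqHarnack}, $J$ changes by at most a bounded factor on this segment, and the second estimate follows.
\end{proof}

\begin{lemma}[No concentration at the axes]\label{LemmaAxis}
Let $k_i$ be dilates of admissible solutions, all defined on an open annulus $U$ centered at $0$. If $k_i\to k_0$ locally uniformly on $U\cap\Pi$, then the convergence is locally uniform on $U$.
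\end{lemma}

\begin{proof}
Consider a point $(0,b_0)\in U$. We have $\cM a^2=2(p+1)+4|\nabla a|^2\geq1$, and $\cM(b-b_0)^2\leq C$ near this point. For small $\eta>0$, let $M=\eta^{-2}\sup k_0$, with the supremum taken over a fixed neighborhood of the point. Then
\[
 k_i+M(b-b_0)^2-CMa^2
\]
is a supersolution for $\cM$ on $\{a\leq a_1,\ |b-b_0|\leq\eta\}$. It attains its minimum where $a=a_1$ or $|b-b_0|=\eta$. For $a\leq a_1\leq\eta$, this gives
\[
 k_i(a,b_0)\geq k_0(0,b_0)-C\eta-CMa_1^2-o(1)\qquad(i\to\infty),
\]
locally uniformly in $b_0$. Choose first $\eta$ and then $a_1$ small, and recall that $k_i\leq k_0$. The other axis is treated in the same way.
\end{proof}

\subsection{The scale of the solutions}

\begin{proposition}[Sharp two-sided bound]\label{PropSharp}
Define $\lambda$ by $\lambda^{\beta_0}=1-\tau$. For $\tau$ close to $1$, all admissible solutions satisfy
\[
 \delta\simeq(1+r/\lambda)^{-\beta_0}\qquad\text{on }\overline\Omega.
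\]
\end{proposition}

\begin{proof}
Put $\psi^\pm=\psi_0\pm M\psi_{\beta_1}$. We take $M$ so large that $\mp\cN\psi^\pm\geq r^{-4-\beta_1}$ on $\{r\geq1\}$, and $\psi^-<0$ on $\{r=1\}$. We have $|B(\psi^\pm)|\leq Cr^{-3-2\beta_0}\leq Cr^{-4-\beta_1}$, because $\beta_0>2$.

\pfstep{Lower bound.} By \eqref{EqExp}, $P(k_0-\eps\psi^-)<0$ on $\{r\geq1\}$ for all $\eps\in(0,\eps_1]$, if $\eps_1$ is small. We may also assume that $\eps_1(\psi^-)^{(\lambda)}<\lambda^{\beta_0}=k_0-k$ on $\pa\Omega$. Consider the inequality
\[
 k<k_0-\eps(\psi^-)^{(\lambda)}\qquad\text{on }\overline\Omega\cap\{r\geq\lambda\}.
\]
It holds for $\eps=0$, and it holds on the boundary of this set for all $\eps\leq\eps_1$. Interior touching is impossible, so it holds for $\eps=\eps_1$. Thus $\delta\geq c(r/\lambda)^{-\beta_0}$ for $r\geq C\lambda$. Since $\delta$ decreases along rays, the lower bound follows.

\pfstep{Upper bound in terms of an unknown scale.} Fix $\beta$ with
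\[
 2\gamma<\beta<N-1.
\]
Multiply $\psi^+$ and $\psi_\beta$ by constants so that $\psi^+\geq r^{-\beta_0}k_0$ and $\psi_\beta\geq r^{-\beta}k_0$ on $\{r\geq1\}$. For $\eta\in[0,1]$, let $\Psi_\eta=2\eps(\eta\psi^++\psi_\beta)$. On $\{r\geq1\}$,
\[
 -\cN\Psi_\eta\geq c\eps\bigl(\eta r^{-4-\beta_1}+r^{-4-\beta}\bigr),\qquad |B(\Psi_\eta)|\leq C\eps^2\bigl(\eta^2r^{-3-2\beta_0}+r^{-3-2\beta}\bigr).
\]
Fix $\eps\in(0,1)$ so small that $P(k_0-\Psi_\eta)>0$ there for all $\eta$. For $1-\tau<\eps$, let $r_*>0$ be the least number such that $\delta\leq\eps$ on $\overline\Omega\cap\{r\geq r_*\}$. Then $\delta=\eps$ at some point with $r=r_*$.

Consider the inequality $k>k_0-\Psi_\eta^{(\mu)}$ on $\overline\Omega\cap\{r\geq\mu\}$. It holds on $\{r=\mu\}$ if $\mu\geq r_*$. It holds on $\pa\Omega$ if $\eta\mu^{\beta_0}\geq(C_1\lambda)^{\beta_0}$, for a suitable constant $C_1$. Start with $\eta=1$ and with $\mu$ so large that the set is empty. Decrease $\mu$ to $\mu_*:=\max(r_*,C_1\lambda)$, and then decrease $\eta$ to $(C_1\lambda/\mu_*)^{\beta_0}$. No touching can occur, so
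\begin{equation}\label{EqUp}
 \delta\leq C(\lambda/r)^{\beta_0}+C(\mu_*/r)^\beta\qquad\text{for }r\geq\mu_*.
\end{equation}
It remains to prove that $r_*\leq C\lambda$.

\pfstep{A rapidly decaying limit.} Suppose that $r_*/\lambda\to\infty$ along a sequence $\tau\to1$. Integrate \eqref{EqLeaf} along the leaves, up to their first intersection with $\pa\Omega$, where $\delta=1-\tau$. This shows that $\delta\to0$ locally uniformly on $\Omega\cap\Pi$. By Lemma~\ref{LemmaAxis} and the monotonicity of $\delta$, we conclude that $r_*\to0$.

Dilate the solutions so that $r_*$ becomes $1$. By Lemma~\ref{LemmaBasic}, a subsequence converges locally uniformly on $\Pi$. We denote the limit by $k=(1-\delta)k_0$ again. By Lemma~\ref{LemmaAxis}, $\delta$ does not vanish identically. By \eqref{EqUp}, we have $\delta\leq Cr^{-\beta}$ for $r\geq1$.

On the open set $\{\delta>0\}$, Proposition~\ref{PropJ} and Lemma~\ref{LemmaReg} show that the convergence is smooth. So $k$ is a solution with $H>0$ there. By Lemma~\ref{LemmaOut}, it satisfies
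\begin{equation}\label{EqFast}
 |\delta_\sigma|+J\leq Cr^{-\beta/2}\qquad\text{for $|\sigma-\sigma_0|\leq1$ and large $r$}.
\end{equation}

\pfstep{The flux argument.} The leaves solve $d\sigma/d\rho=f(\sigma)$, where $f\in C^{1,\alpha}$ and $f'(\sigma_0)=-\gamma/N$. They are thus the level sets of a function
\[
 \ell=e^{\gamma\rho/N}\ell_0(\sigma),\qquad \ell_0\in C^1,\quad \ell_0(\sigma_0)=0,\quad \ell_0'(\sigma_0)=1.
\]
By \eqref{EqLeaf}, the positivity of $\delta$ propagates outward along the leaves. Hence $\{\delta>0\}$ contains a region $\{\ell\in I,\ \rho\geq\rho_0\}$, where $I$ is a bounded open interval.

The integral curves of $\nabla\rho$ solve $d\sigma/d\rho=-m_\sigma/(2m)$. By \eqref{EqM0} and \eqref{EqFast}, the right hand side is $f(\sigma)+O(r^{-\beta/2})$. Along these curves we therefore have $|d\ell/d\rho|\leq Ce^{(\gamma-\beta/2)\rho/N}$, which is integrable since $\beta>2\gamma$. Starting at large $\rho$, we obtain two integral curves $\sigma_1(\rho)<\sigma_2(\rho)$ which remain in the region for all larger $\rho$, and along which $\ell$ has different limits. Thus $\sigma_2-\sigma_1\geq cr^{-\gamma}$.

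The flux of $e^\rho\nabla\rho$ through the segment of a level set of $\rho$ between these two curves is
\[
 \mathcal F(\rho)=\int_{\sigma_1}^{\sigma_2}e^\rho\frac{m}{\sj}\,d\sigma.
\]
Since $\operatorname{div}_h(e^\rho\nabla\rho)=Ve^\rho$, and since $V\leq\frac{N-1}Nm$ by \eqref{EqM0} and $m\geq m_0$, we have
\[
 \mathcal F'=\int_{\sigma_1}^{\sigma_2}e^\rho\frac{V}{\sj}\,d\sigma\leq\frac{N-1}{N}\mathcal F.
\]
Hence $\mathcal F\leq Ce^{(N-1)\rho/N}$. But $m/\sj\simeq J^{-1}\geq cr^{\beta/2}$, so $\mathcal F\geq ce^\rho r^{\beta/2-\gamma}\geq ce^\rho$. This contradiction completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{Thm}}\label{SP}

\pfstep{Construction of the metric.} Take admissible solutions with $\tau\to1$, as provided by Proposition~\ref{PropEx}, and dilate them so that $\lambda$ becomes $1$. Their domains exhaust $\E$. By Proposition~\ref{PropSharp}, on each ball $\theta$ is bounded by a constant less than $1$. Proposition~\ref{PropJ} and Lemmas~\ref{LemmaSup} and \ref{LemmaReg} give a subsequence which converges smoothly to a solution $k\geq0$ on $\E$ with
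\begin{equation}\label{EqFinal}
 0<H\leq C,\qquad \delta\simeq(1+r)^{-\beta_0}.
\end{equation}
In particular $k$ is not identically zero, and $\cM k\leq0$ gives $k>0$.

Let $g$ be the smooth Ricci-flat metric on $\R^n$ given by Proposition~\ref{PropRic}. The proper function $r$ is Lipschitz with respect to $g$, because $H\leq C$. Hence $g$ is complete.

\pfstep{Proof of \eqref{ItHol}.} Over $\Pi$, a bivector tangent to $\Sph^p$ is an eigenvector of the curvature operator of the doubly warped product, with eigenvalue $(1-|\nabla a|^2)/a^2=X$. For bivectors tangent to $\Sph^q$ the eigenvalue is $Y$, and for mixed bivectors it is $-\la\nabla a,\nabla b\ra/(ab)=Z$.

Approach the origin from all directions. We find that the curvature operator at $0$ acts on $\Lambda^2\R^{p+1}$, $\Lambda^2\R^{q+1}$, and $\R^{p+1}\otimes\R^{q+1}$ by the nonzero scalars
\[
 \tfrac{q+1}{p}k(0),\qquad \tfrac{p+1}{q}k(0),\qquad -k(0),
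\]
respectively. It is therefore invertible. Its image is contained in the holonomy algebra, which is thus $\mathfrak{so}(n)$.

\pfstep{Proof of \eqref{ItD} and \eqref{ItT}.} Let $R_i\to\infty$, and let $z_i\in\R^n$ be points for which $R_i^{-1}(a,b)(z_i)$ converges. Let $\cB$ be the model, namely $\cC$ or a dilate of $\cB_\pm$, whose leaf contains the limit. We claim that $(\R^n,R_i^{-2}g,z_i)\to\R\times\cB$. It suffices to prove this along a subsequence of any given sequence. We replace $g,a,b$ by their rescalings.

We first find base points away from the axes. Along a unit speed integral curve of $\nabla\rho$, the function $e^{\rho/N}$ increases at the rate $e^{\rho/N}w/N\geq c$, whereas $r$ increases at a bounded rate. So there are points $z_i'$ within distance $2$ of $z_i$ whose images converge, after passing to a subsequence, to a point of $\Pi$. Let $\cB'$ be the model whose leaf passes through this point.

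By \eqref{EqFinal} and Lemma~\ref{LemmaOut}, we have $m\to m_0$, $m_\sigma\to\pa_\sigma m_0$, and $\sj\to0$ locally uniformly on $\Pi$. In the notation of Lemma~\ref{LemmaJac}, this gives $s_1\to\dot\sigma$ and $s_2\to0$. By \eqref{EqEin} and \eqref{EqM0}, it also gives $K\to0$.

Parametrize the level curve of $\rho$ through $z_i'$ by arc length $t$, and extend $t$ to be constant along the integral curves of $\nabla\rho$. In the coordinates $(\rho,t)$,
\[
 h=\frac{d\rho^2}{m}+\phi^2dt^2,\qquad \pa_\rho\log\phi=\frac{K-s_2^2}{m},\qquad \pa_\rho\sigma=-\frac{m_\sigma}{2m}.
\]
On the initial curve, $\phi=1$ and $|\pa_t\sigma|=s_2$. It follows that these coordinates eventually cover any given compact subset of $\R^2$. Moreover, locally uniformly, $\phi\to1$ and $(a,b)$ converges to the leaf of $\cB'$, parametrized by $\rho$. We thus obtain embeddings of an exhaustion of $U=\R\times(\cB'\cap\{s>0\})$ into $\R^n$, under which the metrics converge in $C^0$ to that of $U$.

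In particular, the sequence is non-collapsed. For $z_i=0$, this proves that $g$ has Euclidean volume growth. Pass to a Gromov--Hausdorff limit $M_\infty$. The embeddings converge to an injective local isometry $\iota\colon U\to M_\infty$ with open image, which extends to a Lipschitz map on $\R\times\cB'$.

This extension is proper. Indeed, $s$ is bounded on preimages of bounded sets, because $r$ is Lipschitz. So is $t$, since otherwise a bounded subset of $M_\infty$ would contain infinitely many disjoint balls of a fixed radius. Thus $\Sigma=\iota(\{s=0\})$ is closed and has Hausdorff dimension at most $\max(p,q)+1\leq n-3$. Moreover, $\iota(U)$ is open and closed in $M_\infty\setminus\Sigma$.

We now use the following theorem of Cheeger and Colding \cite[\S3]{CC}. In a non-collapsed limit of $n$-manifolds with Ricci curvature bounded below, let $\Sigma$ be a closed set with $\mathcal H^{n-1}(\Sigma)=0$. Then each point outside $\Sigma$ is joined to almost every other point by a minimizing geodesic which avoids $\Sigma$. It follows that $M_\infty\setminus\Sigma=\iota(U)$, and that $M_\infty$ is the completion $\R\times\cB'$ of $U$. The limit of the points $z_i$ lies in $M_\infty$, so the leaves of $\cB'$ and $\cB$ meet. Hence $\cB'=\cB$, proving the claim.

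Taking $z_i=0$ gives \eqref{ItD}. Taking $z_i=(0,y_i)$ with $R_i=|y_i|$, or $z_i=(x_i,0)$ with $R_i=|x_i|$, gives \eqref{ItT}.

\pfstep{Proof of \eqref{ItRate}.} The submanifold $\{x=0\}$ is the fixed point set of $O(p+1)$, and its induced metric is $\delta^{-1}db^2+b^2g_{\Sph^q}$. By \eqref{EqFinal}, the orbit of radius $b\geq1$ has intrinsic distance comparable to $b^{1+\beta_0/2}=b^\gamma$ from $0$. The same argument applies to $\{y=0\}$. \qed

\end{document}
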